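\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[letterpaper,centering,text={5.5in,8.5in}]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\Af}{\mathbb A}
\newcommand{\DD}{\mathbb D}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\Cont}{\operatorname{Cont}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ord}{\operatorname{ord}}
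\newcommand{\Gr}{\operatorname{Gr}}

\title{On the Symplectic Cohomology Ring of a Smooth Affine Variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This article expresses the symplectic cohomology of an arbitrary smooth complex affine variety, with its product and Batalin--Vilkovisky operator, in terms of algebraic geometry. It is the semi-infinite homology of the space of Laurent series loops, and the pair-of-pants product is obtained by letting two poles collide. The result holds over the integers and gives the isomorphism predicted by Budur's Loop--Floer conjecture. When the first Chern class vanishes, we deduce that symplectic cohomology carries a Galois action and a grading by weights. For log Calabi--Yau varieties we obtain an integral theta basis with non-negative structure constants and, when the mirror is smooth, a formula for its Betti numbers in terms of the weight filtration.
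\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A smooth complex affine variety $U$ carries an exact symplectic structure, unique up to deformation, and hence has a symplectic cohomology $SH^*(U)$ \cite[\S4b]{Se}. This is a Batalin--Vilkovisky (BV) algebra. Its differential and its operations count solutions of a nonlinear elliptic equation, although $U$ itself is given by finitely many polynomials. Our purpose is to describe the whole algebra in terms of those polynomials.

The question comes from mirror symmetry. Gross--Hacking--Keel \cite{GHK} conjectured that, for a log Calabi--Yau variety, $SH^0(U)$ is the ring of functions on the mirror and has a basis of theta functions. Pascaleff \cite{Pa} constructed such a basis for surfaces and found the leading terms of the product. His method proves that certain moduli spaces are empty, and he left open the enumeration of the others.

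Much has been learned since. Ganatra--Pomerleano \cite{GP}, building on \cite{Se,Mc}, constructed for every $U$ a multiplicative spectral sequence converging to $SH^*(U)$, whose first page depends only on the topology of a compactification. Pomerleano \cite{Po} proved that it degenerates in degree zero for log Calabi--Yau pairs of any dimension. Diogo--Lisi \cite{DL} computed the differential for complements of smooth divisors under monotonicity assumptions. For log Calabi--Yau surfaces the ring can be obtained from homological mirror symmetry \cite{HK,Va}. In general, the higher differentials and the lower terms of the product were expected to require a chain-level logarithmic Gromov--Witten theory \cite[\S1.2]{GP}.

We shall see that this information is contained in the singularities of the algebraic loop space.

\begin{definition}
For a closed embedding $U\subset\Af^N$, let $\cL_k$ be the scheme of points $\gamma\in U(\C((z)))$ whose coordinates have poles of order at most $k$. The \emph{loop cohomology} $LH^*(U)$ is the direct limit over $k$ of the homology of semialgebraic Borel--Moore chains of finite codimension in $\cL_k$.
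\end{definition}

Details are in section \ref{sec:loops}. The homology theory is due to Drinfeld \cite{Dr}. Using the collision families of Kapranov--Vasserot \cite{KV}, Budur \cite{Bu} recently gave it a \emph{fusion product}, and a BV operator that comes from rotating $z$. He conjectured that, with rational coefficients, the result is isomorphic to $SH^*(U)$ as a filtered BV algebra \cite[Conjecture 1.3]{Bu}. He obtained an isomorphism of algebras for log Calabi--Yau surfaces with maximal boundary and smooth mirror, by computing both sides through mirror symmetry. Earlier links between algebraic loops and Floer theory appear in \cite{Gi,AK,BBLN}.

\begin{theorem}\label{thm:main}
Let $U$ be a smooth complex affine variety and $\K$ a commutative ring. There is an isomorphism
\[
\Phi: LH^*(U;\K)\longrightarrow SH^*(U;\K)
\]
that takes the fusion product to the pair-of-pants product, rotation to the BV operator, and the filtration by pole order to the action filtration. It commutes with the canonical maps from $H^*(U;\K)$. It preserves the $\Z/2$--grading, and the $\Z$--grading determined by any continuous trivialization of the canonical bundle.
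\end{theorem}

Both filtrations refer to a polarized compactification, chosen in section \ref{sec:basics}. There is no Calabi--Yau or monotonicity hypothesis, and the proof uses no virtual techniques.

The left side makes sense in \'etale cohomology. This gives symplectic cohomology structures that are not visible in Floer's equation.

\begin{theorem}\label{thm:weights}
Let $U$ have dimension $n$ and $c_1(U)=0$, and fix a $\Z$--grading.
\begin{enumerate}
\item If $U'$ is conjugate to $U$ by a field automorphism of $\C$, then $SH^*(U;\Z/m)$ and $SH^*(U';\Z/m)$ are isomorphic as $\Z/2$--graded BV algebras, for every $m\geq1$.
\item For a sufficiently large finitely generated field of definition $F$, the absolute Galois group of $F$ acts on the algebra $SH^*(U;\Q_\ell)$. The maps $H^*(U)\to SH^*(U)$ and $\Delta:SH^j(U)\to SH^{j-1}(U)(-1)$ are equivariant.
\item There is a decomposition $SH^j(U;\C)=\bigoplus_{\nu=0}^n SH^{j,\nu}$ for which the product has bidegree $(0,0)$ and $\Delta$ has bidegree $(-1,-1)$. For a suitable splitting of the weight filtration, the part of $H^j(U)$ of weight $j+\nu$ maps to $SH^{j,\nu}$.
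\end{enumerate}
\end{theorem}

We then return to the setting of \cite{Pa}, in all dimensions.

\begin{theorem}\label{thm:lcy}
Suppose that $U=Y\setminus D$ has a nowhere vanishing algebraic volume form $\Omega$ with at most simple poles along $D$.
\begin{enumerate}
\item $SH^*(U;\Z)$ vanishes in negative degrees, and $SH^0(U;\Z)$ has a basis $\{\theta_p\}$ indexed by $U^{\mathrm{trop}}(\Z)$. The structure constants are multiplicities of algebraic cycles, and hence non-negative integers.
\end{enumerate}
Suppose further that $\Omega$ has a pole along every component of $D$, and that $D$ has a zero-dimensional stratum.
\begin{enumerate}\setcounter{enumi}{1}
\item Every smooth affine variety $U'$ whose Liouville completion is isomorphic to that of $U$ has $\Gr^W_{2n}H^n(U')\neq0$.
\item If $U^\vee=\Spec SH^0(U;\C)$ is smooth, then $SH^*(U;\C)$ is the BV algebra of polyvector fields on $U^\vee$, and
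\begin{equation}\label{eq:pw}
\dim H^{n-\nu}(U^\vee)=\sum_j\dim\Gr^W_{j+\nu}H^j(U).
\end{equation}
\end{enumerate}
\end{theorem}

The statement about polyvector fields is Budur's theorem on $LH^*(U)$, transported by $\Phi$. Formula \eqref{eq:pw} is part of the mirror P=W prediction of \cite{HKP}. Parts (2) and (3) of Theorem \ref{thm:lcy} are the only places where we use results of \cite{Bu}.

Here is the idea of the proof of Theorem \ref{thm:main}. We count planes that solve Floer's equation, converge to a periodic orbit at infinity, and are meromorphic near the origin for the integrable complex structure. The Laurent expansion at the origin is a point of $\cL_k$, and we require it to lie on a given chain. These are the log PSS curves of \cite{GP}, for which the known difficulty is that trees of spheres bubble off at the pole. We never examine these trees. Ampleness excludes bubbles anywhere else, so a sequence of planes converges on a circle around the origin. By Cauchy's formula the Laurent expansions then converge in $\cL_k$. Bubbling thus becomes passage to a lower stratum of $\cL_k$, and its effect is recorded by the boundary of the chain. The same reasoning applies when two poles collide, and this gives the product.

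Section \ref{sec:conventions} fixes conventions. Section \ref{sec:loops} constructs local finite-dimensional models for formal and for convergent loops. Section \ref{sec:liouville} builds a symplectic form that has torus symmetry near the divisor and still tames the integrable structure, and sets up Floer theory in the compactification. The map $\Phi$ is defined in section \ref{sec:map} and shown to be an isomorphism in section \ref{sec:low}. The last two sections prove Theorems \ref{thm:weights} and \ref{thm:lcy}.

\section{Symplectic cohomology and holomorphic curves}\label{sec:conventions}

We use the sign conventions of \cite[\S2]{Pa}, with $S^1=\R/\Z$. Thus $\omega=d\lambda$, $\iota_Z\omega=\lambda$ and $\omega(\cdot,X_H)=dH$, so that $\lambda(X_H)=ZH$. The action of a loop $x$ is $\cA_H(x)=-\int x^*\lambda+\int H\,dt$. A solution of Floer's equation
\[
\partial_su+J(\partial_tu-X_{H_s})=0
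\]
has its output at $s=-\infty$, and satisfies
\begin{equation}\label{eq:action}
\frac{d}{ds}\cA_{H_s}(u(s,\cdot))=-\|\partial_su\|^2+\int_{S^1}\partial_sH_s\,dt .
\end{equation}
Here $\|\cdot\|$ is the norm in $L^2(S^1)$.

The symplectic cohomology of a Liouville domain $M$ is the direct limit of the Floer cohomologies of Hamiltonians that are linear in the Liouville coordinate $r$ near $\partial M$. Each orbit $x$ contributes its orientation line $o_x$, which comes from Cauchy--Riemann operators on the plane with asymptotics given by $x$. Different trivializations along $x$ are compared using complex orientations. The product counts pairs of pants, and the BV operator $\Delta$ counts cylinders whose input turns once relative to the output; see \cite{Ab,Ri}. We suppress the Koszul signs that depend only on degrees.

We take for granted the usual transversality and gluing theory at non-degenerate orbits, and Gromov compactness in a closed manifold. We also use the integrated maximum principle \cite[Lemma 7.2]{AS}. It applies when $M$ lies in a larger exact manifold and $J$ is cylindrical near $\partial M$. It requires that, near $\partial M$ and outside $M$, the Hamiltonian term be $H\otimes\beta$ with $d\beta\leq0$, where $H$ is, after adding a constant, non-negative and a multiple of $r$ near $\partial M$. It says that solutions with asymptotics in $M$ stay in $M$.

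We work over $\Z$. All our complexes are torsion-free and all homotopies are defined on chains, so the arguments apply after tensoring with $\K$.

\section{Loop spaces}\label{sec:loops}

\subsection{Basics}\label{sec:basics}

We may assume that $U$ is connected of dimension $n\geq1$. Choose a smooth projective $Y$ with $U=Y\setminus D$, where $D=\bigcup D_i$ has simple normal crossings and supports an ample divisor $A=\sum a_iD_i$ with all $a_i>0$. Passing to a multiple of $A$ only reindexes the filtrations. So we may assume that $Y\subset\mathbb P^N$, that $A$ is the hyperplane section at infinity, and that $U\subset\Af^N$.

A loop in $U$ extends to an arc in $Y$, which has a contact order $p=(p_i)$ with the divisors $D_i$. The order of its pole is the \emph{weight} $w(p)=\sum a_ip_i$. Let $\Cont_p$ be the scheme of arcs of contact order $p$. The map $\gamma\mapsto[z^k:z^k\gamma]$ identifies
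\begin{equation}\label{eq:strata}
(\cL_k\setminus\cL_{k-1})_{\mathrm{red}}=\coprod_{w(p)=k}\Cont_p .
\end{equation}
Write $I=I(p)$ for the support of $p$, and $D_I^\circ$ for the corresponding open stratum, with $D_\emptyset^\circ=U$. Let $Q_I\to D_I^\circ$ be the product of the punctured normal bundles of the $D_i$, $i\in I$. It is smooth of dimension $n$. For large $m$ let $\Cont^m_p$ be the image of $\Cont_p$ in the $m$--jets of $Y$. Leading coefficients give a map $\Cont_p^m\to Q_I$. This map and the truncation maps are iterated affine space bundles.

For the product we need loops with two poles. Let $a$ be the coordinate on $\Af^1$ and put $\varpi=z(z-a)$. For a $\C[a]$--algebra $B$, let $\cO_B$ be the $\varpi$--adic completion of $B[z]$. Define $\cL_{k,k'}\to\Af^1$ by
\[
\cL_{k,k'}(B)=\{\gamma\in U(\cO_B[1/\varpi]) \mid z^k(z-a)^{k'}\gamma\in\cO_B^N\}.
\]
The fiber at $a=0$ is $\cL_{k+k'}$. Expanding in $z$ and in $z-a$ identifies the complement of this fiber with $\Gm\times\cL_k\times\cL_{k'}$. Below, $\cL$ stands either for $\cL_{k,k'}$, or for $\cL_k$ with $\varpi=z$.

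\subsection{The local model for formal loops}

For $\cL_k$ the next lemma is contained in \cite[Theorem 6.3]{Dr}, and a relative version is used in \cite{Bu}. We give a proof that covers both cases. It follows Drinfeld's idea of correcting an approximate projector.

\begin{lemma}\label{lem:formal}
There are an affine scheme $S$ of finite type and a finitely presented \'etale surjection $S\times\Af^\infty\to\cL$.
\end{lemma}

\begin{proof}
As $U$ is smooth and affine, there is a polynomial matrix $P$ on $\Af^N$ that restricts on $U$ to a projection onto $TU$. There is also a polynomial map $F:\Af^N\to\Af^N$ with $F=0$ and $dF=1-P$ on $U$.

Expand elements of $\cO_B[1/\varpi]$ as $\sum c_j\varpi^j$, where $c_j\in B[z]$ has degree less than $\deg\varpi$. Let $\ord$ be the order in $\varpi$, and let $\Pi_l$ keep the terms with $j\geq l$. There is an $h$ such that $\ord P_\gamma\geq-h$ for all $\gamma\in\cL(B)$. We take $l$ large, and write $c$ for constants independent of $l$.

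Consider $P^+=\Pi_lP_\gamma$ acting on $\varpi^l\cO_B^N$. The operator
\[
P^+-(P^+)^2=\Pi_lP_\gamma(1-\Pi_l)P_\gamma
\]
factors through the finite free module of terms with $l-h\leq j<l$. By Cayley--Hamilton, $P^+$ is killed by a monic polynomial $f(\zeta)$ divisible by $\zeta^2-\zeta$. This polynomial is independent of $l$ and depends on finitely many coefficients of $\gamma$.

Let $V\to\cL$ parametrize elements $e\in B[\zeta]/(f)$ with $e^2\zeta=e$ and $e(1)=1$. Through $e\mapsto e\zeta$, it is open in the scheme of idempotents of this finite free algebra, and so it is \'etale. It is surjective, since over a field we may take the idempotent of the root $1$. Over $V$ put
\[
E_\gamma=P_\gamma\,e(P^+)\,\Pi_lP_\gamma .
\]
This is an idempotent with image in $\varpi^{l-h}\cO_B^N$. It satisfies $E_\gamma P_\gamma=E_\gamma$, and agrees with $P_\gamma$ on $\varpi^{l+h}\cO_B^N$. If $\gamma\equiv\gamma'$ modulo $\varpi^j$, with the same $e$, then $E_\gamma-E_{\gamma'}$ raises orders by at least $j-c$.

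For $\ord\eta\geq l-h$, let $\exp_\eta$ be the time-one flow of the vector field $P(\cdot)\eta$. Its series converges $\varpi$--adically and defines an automorphism of $V_B$. We have $\exp_\eta\gamma=\gamma+P_\gamma\eta+q(\gamma,\eta)$, where $q$ is at least quadratic in $\eta$. Put $\Pi=\Pi_{l-2h}$, and define $S\subset V$ by $E_\gamma\Pi\gamma=0$. We claim that
\begin{equation}\label{eq:chart}
\{(\gamma,\eta)\mid\gamma\in S,\ E_\gamma\eta=\eta\}\longrightarrow V,\qquad(\gamma,\eta)\mapsto\exp_\eta\gamma
\end{equation}
is an isomorphism. Given $\gamma'\in V(B)$, set $\gamma=\exp_{-\eta}\gamma'$. The two conditions on the left are together equivalent to $\eta=E_\gamma(\Pi\gamma+\eta)$, that is, to
\[
\eta=E_\gamma\bigl(\Pi\gamma'-q(\gamma,\eta)\bigr).
\]
Changing $\eta$ by a term of order $j$ changes the right side by a term of order at least $j+l-c$. So there is exactly one solution, which proves the claim.

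Next, let $\gamma\in S(B)$, and write $\gamma=\gamma_{<j}+\xi$ with $\xi=\Pi_j\gamma$ and $j\gg l$. Modulo $\varpi^{j+1}$, the equations $F(\gamma)=0$ and $E_\gamma\Pi\gamma=0$ become
\[
(1-P_\gamma)\xi\equiv-F(\gamma_{<j}),\qquad P_\gamma\xi\equiv-E_{\gamma_{<j}}\Pi\gamma_{<j},
\]
where $E_{\gamma_{<j}}$ is given by the same formula as $E_\gamma$. Adding them expresses the $j$th coefficient of $\gamma$ as a polynomial in $a$, $e$ and the earlier coefficients. Hence $S$ has finite type.

Finally, the image of $E$ is dual to a countably generated projective $\cO(S)$--module that has infinite rank at every point. Such a module over a Noetherian ring is free \cite{Ba}. So the left side of \eqref{eq:chart} is $S\times\Af^\infty$.
\end{proof}

\subsection{Chains}\label{sec:chains}

For $S$ of finite type, let $C(S)$ be the complex of semialgebraic Borel--Moore chains on $S(\C)$; compare \cite[\S9.2]{KS}. A $j$--chain is a finite integral combination of oriented $j$--dimensional semialgebraic submanifolds, considered up to sets of smaller dimension. The submanifolds need not be closed, and $\partial$ records their frontiers with multiplicity. This complex computes Borel--Moore homology. Chains pull back along smooth morphisms, using the complex orientation of the fibers, and this commutes with $\partial$.

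Define $C(S\times\Af^\infty)=\varinjlim_m C(S\times\Af^m)$, graded by the parity of the dimension. This depends only on the scheme $V=S\times\Af^\infty$. Indeed, for a second presentation, each projection $V\to S'\times\Af^{m'}$ factors through some $S\times\Af^m$, and the resulting morphism is smooth by the infinitesimal criterion. A finitely presented affine \'etale scheme over $V$ is again a product of this kind. We may therefore define
\[
C(\cL)=\ker\bigl(C(V)\rightrightarrows C(V\times_\cL V)\bigr).
\]
Chains satisfy \'etale descent, so the choice of $V$ does not matter.

Chain groups ignore nilpotents and are additive under stratification. By \eqref{eq:strata} we have, as groups,
\[
C(\cL_k)=\bigoplus_{w(p)\leq k}C(\Cont_p),\qquad C(\Cont_p)=\varinjlim_mC(\Cont_p^m).
\]
The subcomplexes $C(\cL_w)$ filter $C(\cL_k)$. By Poincar\'e duality, the $w$th graded piece has cohomology $\bigoplus_{w(p)=w}H^*(\Cont_p)$. We set
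\[
LH^*(U)=\varinjlim_kH^*(C(\cL_k)).
\]

A \emph{cell} is the preimage of an oriented semialgebraic submanifold of some $\Cont_p^m$. In $\cL_{k,k'}$ we also allow submanifolds of $\Gm\times\Cont_p^m\times\Cont_q^m$. Every chain is a finite sum of cells. We only use cells defined over a fixed countable real closed field $R\subset\R$, chosen so that all our varieties are defined over $R(i)$. This does not change the cohomology of the graded pieces, and hence does not change $LH^*(U)$. The advantage is that \emph{there are only countably many cells}.

For chains $\sigma$ on $\cL_k$ and $\tau$ on $\cL_{k'}$, regard $(0,\frac12]\times\sigma\times\tau$ as a chain on $\cL_{k,k'}$. The \emph{fusion product} $\sigma*\tau\in C(\cL_{k+k'})$ is minus the part of its boundary over $a=0$. It is a chain map because $\partial^2=0$. For cycles,
\begin{equation}\label{eq:fusion}
\partial\bigl((0,\tfrac12]\times\sigma\times\tau\bigr)=\{\tfrac12\}\times\sigma\times\tau-\sigma*\tau .
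\end{equation}
The chain $\Delta\sigma$ is the pushforward of $S^1\times\sigma$ under $(\theta,\gamma)\mapsto\gamma(e^{-2\pi i\theta}z)$.

Suppose that $\Omega$ is a continuous trivialization of $K_U$. Let $\mu$ be its winding number, relative to a local generator of $K_Y(D)$, along a small circle in a convergent arc. This is a locally constant function on $\Cont_p$. For algebraic $\Omega$ it equals $\sum_ip_i(1+\ord_{D_i}\Omega)$. A cell of real codimension $c$ in $\Cont_p$ is given degree $c+2\mu$. We check in \eqref{eq:degree} that $\partial$ has degree one.

\begin{remark}\label{rem:sheaf}
Sheafifying these chains gives, on each chart, the pullback of the dualizing complex of $S$, compatibly with changes of chart. This is the renormalized dualizing complex of \cite{Dr,Bu}, made periodic if there is no grading. The natural map from $H^*(C(\cL_k))$ to its hypercohomology is an isomorphism. This follows by induction on $k$ from the localization sequences, since both sides give $H^*(\Cont_p)$ on a stratum. Formula \eqref{eq:fusion} is the Borel--Moore specialization by which fusion is defined in \cite{Bu}.
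\end{remark}

\begin{example}
For $U=\C$, the scheme $\cL_k$ is an affine space, with cohomology in degree $-2k$. So the limit is zero. For $U=(\C^\times)^n$, the reduced loop space is the disjoint union of the spaces $z^pU(\C[[z]])$, $p\in\Z^n$. Since $z^p(z-a)^q$ tends to $z^{p+q}$, the degree zero part of $LH^*(U)$ is the ring of Laurent polynomials.
\end{example}

\subsection{The local model for convergent loops}

Let $\DD$ be the closed unit disk, and $\mathcal H$ the algebra of holomorphic functions on it of class $W^{2,2}$. Let $\cL^{an}$ be the space of meromorphic maps $\DD\dashrightarrow U$ of this class with the poles allowed in $\cL$, where $|a|<1$. Multiplying $\gamma$ by $z^k$, or by $z^k(z-a)^{k'}$, embeds $\cL^{an}$ in the Hilbert space $\mathbb H=\mathcal H^N$, or $\mathbb H=\C\times\mathcal H^N$. Laurent expansion gives a continuous map $\cL^{an}\to\cL(\C)$.

\begin{lemma}\label{lem:analytic}
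Let $\gamma_0\in\cL^{an}$. Fix a chart $S\times\Af^\infty\to\cL$ and a lift of $\gamma_0$ to it. Near $\gamma_0$ there is a decomposition $\cL^{an}\cong S'\times\mathbb B$, where $S'\subset\C^M$ is a germ of analytic space and $\mathbb B$ is a ball in a complex Hilbert space, with two properties.
\begin{enumerate}
\item The inclusion in $\mathbb H$ extends to a holomorphic embedding $\iota$ of a neighborhood of the origin in $\C^M\times\mathbb B$.
\item The map $\cL^{an}\to S$ factors through a smooth morphism $S'\to S$.
\end{enumerate}
\end{lemma}

Given finitely many chains, we may enlarge $S$ so that they come from $S$. Each such chain $\sigma$ then becomes $\sigma'\times\mathbb B$, for a chain $\sigma'$ on $S'$, and $(\partial\sigma)'=\partial\sigma'$.

\begin{proof}
Clearing denominators in generators of the ideal of $U$ gives a polynomial map $\mathcal F$ from $\mathbb H$ to a power of $\mathcal H$, with zero set $\cL^{an}$. For fixed $a$, its derivative at $\gamma_0$ is multiplication by a matrix $T$ over $\mathcal H$. As $U$ is smooth and affine, there is a matrix $T'$ with $TT'T=\varpi^cT$. The image of $T$ lies in the closed space $\ker(TT'-\varpi^c)$, and contains all elements of that space divisible by $\varpi^c$. Hence $d\mathcal F$ has closed range.

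For large $l$ and $\eta\in\mathcal H^N$, consider the vector field $\gamma\mapsto\varpi^lP_\gamma\eta$. It is polynomial on $\mathbb H$. Its flow preserves $\cL^{an}$, also on points with values in Artin rings, and it fixes $a$ and the class of $\gamma$ modulo $\varpi^{l-c}$. For large $l$ it therefore fixes the map to $S$.

The values of these fields at $\gamma_0$ include every element of $\ker T$ that vanishes to high order at the zeros of $\varpi$. So they form a closed subspace $\Lambda$ of finite codimension in $\ker d\mathcal F$. Choose a closed space of vectors $\eta$ mapping isomorphically to $\Lambda$, and a small ball $\mathbb B$ in it. By the inverse function theorem, the time-one flows identify $(\gamma_0+\Lambda^\perp)\times\mathbb B$ with $\mathbb H$ near $\gamma_0$. Thus $\cL^{an}\cong S'\times\mathbb B$, where $S'$ is the zero locus of $\mathcal F$ on $\gamma_0+\Lambda^\perp$. On $\Lambda^\perp$ the map $d\mathcal F$ has closed range and finite-dimensional kernel. So $S'$ is an analytic subspace of a finite-dimensional submanifold, which gives (1).

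It remains to prove that $S'\to S$ is smooth. Let $B\to\bar B$ be a surjection of local Artin $\C$--algebras with kernel $\C\varepsilon$. Take $\bar\gamma\in S'(\bar B)$ and a lift of its image to $S(B)$. The product structure of the chart gives a formal loop $\gamma^f\in\cL(B)$ lifting both. Since $U$ is smooth, $\bar\gamma$ also lifts to a point $\gamma^1$ of $U$ over $(\mathcal H\otimes B)[1/\varpi]$, with the same value of $a$.

We have $\gamma^f-\gamma^1=\varepsilon\xi$ for a formal Laurent series $\xi=P_{\gamma_0}\xi$. For large $j$, the loop $\gamma^1+\varepsilon P_{\gamma_0}\xi_{<j}$ is convergent, lies in $U$, and agrees with $\gamma^f$ to high order. It is therefore a point of $\cL^{an}(B)$ with the required image in $S$. Its projection to $S'$ is the lift we need.
\end{proof}

At a point $\gamma$ of this model, let $\Lambda_\gamma$ be the tangent space to the factor $\mathbb B$, viewed as a complex space of sections of $\gamma^*TU$ over $\partial\DD$. It has finite codimension in the tangent space to the disks with the same poles and contact orders as $\gamma$. That tangent space is $H^0(\DD,\gamma^*TY(-\log D))$. Consequently, in any trivialization over $\partial\DD$, the projection of $\Lambda_\gamma$ to the Hardy space $\mathcal H^n$ is Fredholm, and its projection to the complement is compact.

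In the graded case, use a trivialization in which $\Omega$ is standard. Then the projection of $H^0(\DD,\gamma^*TY(-\log D))$ has complex index $-\mu$. For a cell $\sigma$ of $\cL_k$ we obtain
\begin{equation}\label{eq:degree}
\deg\sigma=-\dim\sigma'-2\operatorname{ind}_\C(\Lambda_\gamma\to\mathcal H^n).
\end{equation}
The index is locally constant. Every jet is realized by a convergent arc, and the radius of $\DD$ plays no role here. So $\partial$ has degree one everywhere. The same argument on $\cL_{k,k'}$ shows that fusion has degree zero.

\section{Construction of the Liouville domain}\label{sec:liouville}

Torus actions near $D$ were used in \cite{Se,Mc,Pa,GP}. We need a version in which the symplectic form still tames the integrable complex structure $J_0$. We start from a K\"ahler form $\omega_0$ Poincar\'e dual to $A$. On $U$ it has the standard primitive $\lambda_0=-d\phi_0\circ J_0$, where $\phi_0=-\frac1{2\pi}\log\|s_A\|$ and $s_A$ is a section defining $A$.

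\subsection{Step 1: circle actions}

\begin{lemma}
There are commuting circle actions $R_i$, defined near $D_i$, that fix $D_i$, rotate its normal bundle once positively, and preserve every $D_j$. There is a symplectic form $\omega$ on $Y$, cohomologous to $\omega_0$ and taming $J_0$, that is $R_i$--invariant near $D_i$ for each $i$.
\end{lemma}

\begin{proof}
Suppose that $R_j$ for $j<i$ and a corresponding form $\omega$ have been constructed. By a partition of unity in holomorphic charts, choose a $J_0$--complex line bundle $\nu\subset TY|_{D_i}$ that is complementary to $TD_i$ and tangent to every other $D_j$. Choose also a Hermitian metric on $\nu$, and a connection on $TY$ for which all the $D_j$ are totally geodesic.

For $j=1,\dots,i-1$ in turn, replace these data near $D_j$ by their $R_j$--averages, using a cutoff function invariant under $R_1,\dots,R_j$. Here $\nu$ is regarded as a real splitting with a Euclidean metric. The tangency conditions are convex, so they persist. Along $D_i\cap D_j$ the splitting and the metric are already invariant, because $R_j$ fixes $TD_j$. With small cutoff regions their change is therefore as small as we like in $C^0$.

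Define $R_i$ by transporting the rotation of $\nu$ through the exponential map. It preserves all the $D_j$ and commutes with the earlier actions. The radial function $r_i$ is invariant under $R_1,\dots,R_i$.

Along $D_i$ the derivative of $R_i$ is nearly $J_0$--linear. So the $R_i$--average $\bar\omega$ of $\omega$ tames $J_0$ near $D_i$. Cartan's formula gives $\bar\omega-\omega=d\alpha$, where $\alpha$ is invariant under the earlier actions and $|\alpha|=O(r_i)$. Take a cutoff function $\chi(r_i)$, equal to one near $D_i$, with $|r\chi'(r)|$ small. Then
\[
\omega+d(\chi\alpha)=(1-\chi)\omega+\chi\bar\omega+d\chi\wedge\alpha
\]
tames $J_0$ and has the required invariance.
\end{proof}

Let $V_i$ generate $R_i$, and let $\rho_i\geq0$ be its Hamiltonian, vanishing on $D_i$. Put $N_i=\{\rho_i<\epsilon_0\}$ for a small $\epsilon_0<\frac12$, and $N_I=\bigcap_{i\in I}N_i$. Each point of $D_I^\circ$ has equivariant Darboux coordinates $y_1,\dots,y_n$ in which $\rho_i=\pi|y_i|^2$ for $i\in I$. Write $\theta_i=\arg(y_i)/2\pi$.

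Fix an $\omega$--compatible almost complex structure $J_1$ that is $R_i$--invariant on $N_i$. It preserves each $TD_i$. The Cayley transform $J\mapsto(J+J_1)^{-1}(J-J_1)$ identifies the tame structures preserving all the $TD_i$ with a convex set. We may therefore interpolate freely between them.

\subsection{Step 2: the Liouville form}

Let $\phi=-\frac1{4\pi}\sum a_i\chi(\rho_i)\log\rho_i\geq0$, where $\chi$ is a cutoff function equal to one near zero. The form $dy_i\circ J_1-i\,dy_i$ has weight one under $R_i$ and vanishes along $D_i$, so it is $y_i$ times a smooth form. Hence $-d\phi\circ J_1$ is locally $-\sum a_id\theta_i$ plus a smooth form. Its differential extends over $Y$, and is Poincar\'e dual to $A$ by Stokes' theorem. So $\omega|_U$ has a primitive $\lambda$ such that
\begin{equation}\label{eq:lambda}
\lambda+d\phi\circ J_1\ \text{ extends smoothly over }Y .
\end{equation}
The function $Z\rho_i=\lambda(V_i)$ tends to $-a_i$ along $D_i$. We shrink $\epsilon_0$ so that it is at most $-\frac12$ on $N_i$.

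Let $G=\sum g_0(\rho_i)$, where $g_0\neq0$ is convex, non-increasing and supported in $[0,\epsilon_0)$. Convexity gives $g_0\leq\epsilon_0|g_0'|$, and so $ZG\geq G$. For $0<c_0<g_0(0)$, the set $M=\{G\leq c_0\}$ is therefore a Liouville domain in $U$.

\begin{lemma}
If $\epsilon_0$ is small, the completion of $M$ is isomorphic to the standard Liouville manifold of $U$.
\end{lemma}

\begin{proof}
Write $\omega=\omega_0+d\alpha$ on $Y$, and let $Z_\tau$ be the Liouville field of $\lambda_\tau=\lambda_0+\tau\alpha$, for $0\leq\tau\leq1$. Then
\[
d\phi_0(Z_\tau)=d\lambda_\tau(Z_\tau,J_0Z_\tau)-\tau\alpha(J_0Z_\tau).
\]
This is positive near $D$, since $d\lambda_\tau$ tames $J_0$ on $Y$ and $|Z_\tau|\to\infty$. So $\lambda_0$ and $\lambda_1$ are homotopic Liouville structures on a large sublevel set of $\phi_0$.

Let $f_j$ be local holomorphic equations of the $D_j$. Near $D_i$, the function $d\arg f_i(V_i)$ is bounded below by a positive constant. For $j\neq i$, the function $V_if_j$ vanishes on $D_i\cup D_j$, so $d\arg f_j(V_i)=O(|f_i|)$. Hence $\lambda_1(V_i)<0$ on $N_i$ for small $\epsilon_0$. It follows that $Z_1G>0$ wherever $G>0$. So, for $\lambda_1$, the sublevel set of $\phi_0$ and $M$ have the same completion. It also follows that the segment from $\lambda_1$ to $\lambda$ consists of Liouville structures on $M$.
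\end{proof}

\subsection{Step 3: Floer theory in the compactification}

\begin{definition}
A Hamiltonian $H:S^1\times Y\to\R$ is \emph{admissible} if
\begin{enumerate}
\item $X_H$ is tangent to every $D_i$;
\item $\lambda(X_H)-H\geq\delta$ on $\mathcal N\setminus D$, for some $\delta>0$ and some neighborhood $\mathcal N$ of $D$;
\item the one-periodic orbits in $U$ with $\cA_H\geq0$ are non-degenerate.
\end{enumerate}
The group $CF^*(H)$ is generated by the orbits in $U$ with $\cA_H>0$.
\end{definition}

Orbits in $\mathcal N\setminus D$ have negative action, so there are finitely many generators. From now on, all Hamiltonian vector fields are tangent to the $D_i$, and all almost complex structures are tame and preserve the $TD_i$. On cylindrical ends and long necks we use admissible Hamiltonians, and structures $J_t$ equal to $J_1$ near $D$.

\begin{lemma}\label{lem:barrier}
Let $u:[s_0,s_1]\times S^1\to U$ solve Floer's equation for such a pair $(H,J_t)$. Suppose that $\cA_H(u(s,\cdot))\geq0$ for all $s$. Put $f(s)=\int\phi(u(s,t))\,dt$. Then
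\[
f(s_1)\leq\max(C,f(s_0))+C\,E(u),
\]
where $E(u)$ is the energy and $C$ depends only on $(H,J_t)$.
\end{lemma}

\begin{proof}
By \eqref{eq:lambda}, the form $\lambda+d\phi\circ J_t$ is bounded. Floer's equation gives
\[
f'(s)=-\int d\phi\bigl(J_t(\partial_tu-X_H)\bigr)dt\leq-\cA_H(u(s,\cdot))-\int(\lambda(X_H)-H)\,dt+C\|\partial_su\| .
\]
Suppose that $f(s)$ is large and that $\|\partial_su\|\leq\eta$, for a small fixed $\eta$. The loop $u(s,\cdot)$ passes close to $D$ and is an approximate trajectory of a flow preserving $D$. By Gronwall's inequality it lies in $\mathcal N$, and so $f'(s)\leq-\delta+C\eta\leq0$. If instead $\|\partial_su\|\geq\eta$, then $f'(s)\leq C'\|\partial_su\|^2$, because $\lambda(X_H)$ is bounded. Now integrate.
\end{proof}

\begin{proposition}\label{prop:compact}
Consider a sequence of solutions of bounded energy on genus zero surfaces with one output, asymptotic to generators. Suppose that they meet $D$ only at marked points, and that the action is non-negative along all ends and necks. Then a subsequence converges, smoothly away from the limits of the marked points, to a broken solution. The limit avoids $D$ away from those points, and breaks only at orbits in $U$.
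\end{proposition}

\begin{proof}
Apply Gromov compactness in $Y$. Lemma \ref{lem:barrier} bounds $f$ uniformly on the output end. So no limit component that contains a circle from this end can lie in $D$. These components include the one to which the end is attached.

Such a component $u$ meets $D$ in a discrete set, with positive multiplicities, as one sees from its graph. Take a small disk away from the marked points, whose boundary avoids $u^{-1}(D)$ and the bubble points. The members of the sequence have intersection number zero with $A$ on this disk. Therefore
\[
0=(u|_{\text{disk}})\cdot A+\sum\omega(\text{bubbles}).
\]
So there are neither bubbles nor intersections with $D$ in the disk.

In particular, $f$ is bounded at the start of each input end or neck attached to this component. We repeat the argument there, and continue away from the output. Since $f$ is bounded, the breaking orbits lie in $U$. They have non-negative action, so they are non-degenerate, and the usual description of breaking applies.
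\end{proof}

Thus counting cylinders in $U$ defines groups $HF^*(H)$, and continuation maps for $H\leq H'$. The action hypothesis holds by \eqref{eq:action}.

\begin{proposition}\label{prop:limit}
$SH^*(U)=\varinjlim_HHF^*(H)$, the limit being over admissible Hamiltonians.
\end{proposition}

\begin{proof}
The Liouville coordinate $r$, equal to one on $\partial M$, is defined on all of $U\setminus M$. It is bounded there, because $ZG\geq G$ gives $c_0r\leq G$. Let $h$ be equal to one inside a collar of $\partial M$, and a convex increasing function of $r$ elsewhere. We take $h=\alpha r-\alpha'$ near $\partial M$ and outside $M$, with $\alpha'>0$.

Fix $c_0<c_1<g_0(0)$ and a large $C$. Let $H_1\geq1$ be a close smoothing of $\max(h,C(G-c_1))$. It equals $h$ near $M$ and $C(G-c_1)$ near $D$. Outside $M$, the function $ZH_1-H_1$ is bounded below by a positive constant, since this holds for both terms of the maximum.

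For generic $m$, let $H^m$ be a small non-degenerate perturbation of $mH_1$, supported inside $M$. These Hamiltonians are admissible and cofinal. Their orbits outside $M$ have negative action. By the maximum principle, $CF^*(H^m)$ is the positive action subcomplex of the usual Floer complex of $M$ with slope $m\alpha$. Continuation from $m$ to $m'$ raises actions by at least $m'-m$, up to a small error. For large $m'$ it therefore maps the whole complex into the positive action subcomplex. So the two direct limits agree.
\end{proof}

By the maximum principle, the Hamiltonians $H^m$ also compute the usual product and BV operator. The \emph{action filtration} $F_kSH^*(U)$ is the union of the images of the groups $HF^*(H)$ with $H<k+1$. Section \ref{sec:low} shows that it is the filtration by weighted winding number around $D$, as in \cite{GP}.

\section{The comparison map}\label{sec:map}

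\subsection{Planes with a pole}

Give $\C$ the cylindrical coordinates $z=e^{-2\pi(s+it)}$, so that the output is at $z=\infty$.

\begin{definition}
Let $H>k$ be admissible, and let $J_t$ be regular for $H$. A \emph{cap datum} is a family $(H_s,J_{s,t})$ that equals $(0,J_0)$ near $\DD$, equals $(H,J_t)$ for $s\ll0$, and satisfies
\begin{equation}\label{eq:cap}
\int_\R\min_{S^1\times Y}(-\partial_sH_s)\,ds>k .
\end{equation}
A \emph{cap} is a solution $u:\C\to Y$ with $u^{-1}(D)\subset\{0\}$ that converges to an orbit $x$ in $U$. For a cell $\sigma$ of $\cL_k$, let $\cM(x,\sigma)$ be the space of caps whose Laurent expansion at the origin lies in $\sigma$.
\end{definition}

Condition \eqref{eq:cap} is open and convex. It holds for $H_s=b(s)H$, where $b$ is non-increasing, equal to one for $s\leq-2$, and zero for $s\geq-1$.

If a cap has contact order $p$, then $\int u(s,\cdot)^*\lambda\to w(p)$ as $s\to\infty$. By \eqref{eq:action}, every loop on the end satisfies
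\begin{equation}\label{eq:energy}
\cA_H(u(s,\cdot))>k-w(p)+E(u|_{[s,\infty)\times S^1}).
\end{equation}
For $w(p)\leq k$ it follows that $x$ is a generator, that the energy is bounded, and that Proposition \ref{prop:compact} applies.

Let $\sigma\subset\Cont_p$. By positivity of intersections, $\cM(x,\sigma)$ is the ordinary moduli space of planes in $Y$ that have intersection numbers $p_i$ with the $D_i$ and whose jet at the origin lies in a given submanifold. We perturb $H_s$ over an annulus outside $\DD$, away from $D$. By unique continuation the universal moduli space is smooth, and evaluation of jets on it is a submersion; compare \cite[\S6]{CM}.

Since there are countably many cells, a generic cap datum makes all the spaces $\cM(x,\sigma)$ regular at once. They are oriented by $o_x$ and the orientation of $\sigma$. Their dimension is $\deg x-\deg\sigma$, read modulo two in the ungraded case. We define
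\[
\Phi(\sigma)=\sum_x\#\cM_0(x,\sigma)\,x,
\]
where $\cM_j$ denotes the part of dimension $j$. Rigid caps avoid all cells of smaller dimension in $\sigma$. So this formula is compatible with subdivision, and defines a map on chains.

\subsection{The differential}

\begin{proposition}\label{prop:chain}
The sets $\cM_0(x,\sigma)$ are finite, and $\Phi:C(\cL_k)\to CF^*(H)$ is a chain map.
\end{proposition}

\begin{proof}
We first describe all caps near a given cap $u_0$, whatever their contact orders. Apply Lemma \ref{lem:analytic} at $u_0|_\DD$, to $\sigma$ and to the cells of a partition of its closure. Let $\operatorname{pr}$ be a holomorphic retraction onto $U$ from a neighborhood in $\C^N$. Consider triples $(y,\eta,u')$, where $(y,\eta)\in\C^M\times\mathbb B$, and $u'$ is a $W^{2,2}$ map from the exterior of $\DD$ to $U$, asymptotic to $x$, with
\[
u'|_{\partial\DD}=\operatorname{pr}\circ\,\iota(y,\eta)|_{\partial\DD}.
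\]
They form a Hilbert manifold, on which Floer's equation for $u'$ is a smooth section of a bundle. By elliptic regularity, the zeros with $y\in S'$ are exactly the caps near $u_0$ with pole order at most $k$.

For fixed $y\in S'$, the linearization $\mathbf D$ is a Cauchy--Riemann operator on the exterior, with boundary values in $\Lambda_\gamma$. If we replace $\Lambda_\gamma$ by $H^0(\DD,\gamma^*TY)$, we obtain a problem equivalent to the linearized equation on the whole plane. The two spaces differ by finitely many complex dimensions, so $\mathbf D$ is Fredholm. Finite-dimensional reduction gives a smooth map
\[
\kappa:\C^M\times\R^{d_0}\to\R^{d_1},\qquad d_0-d_1=\operatorname{ind}\mathbf D,
\]
defined near the origin. For each of our cells $\tau$ we have, near $u_0$,
\begin{equation}\label{eq:kuranishi}
\cM(x,\tau)=\kappa^{-1}(0)\cap(\tau'\times\R^{d_0}).
\end{equation}
Regularity says that $\kappa$ restricted to $\tau'\times\R^{d_0}$ is transverse to zero. In particular
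\begin{equation}\label{eq:dimension}
\dim\cM(x,\tau)=\dim\tau'+\operatorname{ind}\mathbf D .
\end{equation}
If $\tau'$ has branches of several dimensions, this is read on each branch.

Next we compare orientations on different strata. Trivialize over $\partial\DD$, and scale to zero the compact projection of $\Lambda_\gamma$ to the complement of the Hardy space. This is a homotopy of Fredholm problems, and it gives
\[
\det\mathbf D\cong\det\mathbf D_{\mathcal H}\otimes\det(\Lambda_\gamma\to\mathcal H^n).
\]
Here $\mathbf D_{\mathcal H}$ has boundary values in $\mathcal H^n$. It is equivalent to an operator on the plane, so it is oriented by $o_x$. The second factor has a complex orientation. The resulting orientation of $\det\mathbf D$ is continuous in $\gamma$, and is compatible with enlarging $\Lambda_\gamma$ by a finite-dimensional complex space. A change of trivialization changes the two factors by the determinant of a complex Fredholm operator, and has no effect. Taking a trivialization that extends holomorphically to $\gamma^*TY$, we recover the orientation used to define $\Phi$. So in \eqref{eq:kuranishi}, a single orientation of $\R^{d_0}$ and $\R^{d_1}$ serves for all the cells.

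Now take a sequence in $\cM_j(x,\sigma)$. By Proposition \ref{prop:compact}, a subsequence converges on $\C\setminus\{0\}$ to a cap $u_0$, possibly followed by Floer cylinders. Apply Cauchy's formula to $z^ku$ on a circle slightly larger than $\partial\DD$. It shows that the restrictions to $\DD$ converge in $\cL^{an}$, whether or not spheres bubble off at the origin. So $u_0\in\cM(x',\tau)$ for a cell $\tau$ in the closure of $\sigma$. The index of $\mathbf D$ is locally constant and additive under breaking. By \eqref{eq:dimension},
\[
j=\dim_{u_0}\cM(x',\tau)+(\dim\sigma'-\dim\tau')+\sum\operatorname{ind}(\text{cylinders}).
\]
All terms are non-negative. The middle one is positive if $\tau$ lies in the frontier of $\sigma$, and each cylinder contributes at least one. For $j=0$ this proves finiteness.

For $j=1$ there are two kinds of ends. In the first, one rigid cylinder breaks off and $u_0\in\cM_0(x',\sigma)$. The pole order is then unchanged, so convergence is smooth in $Y$ at the origin, and ordinary gluing applies. These ends give $d\Phi(\sigma)$.

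In the second, nothing breaks and $u_0\in\cM_0(x,\tau)$, where $\tau'$ is a face of $\sigma'$ of codimension one. The points of $\tau$ at which the pair fails to be Whitney regular lie in cells of smaller dimension, which $u_0$ avoids. So $\kappa^{-1}(0)$ is a normal slice to $\tau'\times\R^{d_0}$. It meets $\sigma'\times\R^{d_0}$ in one half-open arc for each sheet of $\sigma'$ having $\tau'$ as a face. By the comparison of orientations, the signed number of these ends is the sign of $u_0$ times the coefficient of $\tau$ in $\partial\sigma$. These ends give $\Phi(\partial\sigma)$.
\end{proof}

The proof used only Proposition \ref{prop:compact} and Lemma \ref{lem:analytic}. It therefore applies to one-parameter families of data, to chains on $\cL_{k,k'}$ supported over $0\leq a\leq\frac12$, and to two poles in disjoint disks of any radius. In particular, a path of cap data gives a chain homotopy. Gluing a cap datum to a monotone continuation datum produces another cap datum, so the maps $\Phi$ commute with continuation on cohomology. They visibly commute with the inclusions $\cL_k\subset\cL_{k+1}$. Using Proposition \ref{prop:limit}, we obtain
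\[
\Phi:LH^*(U)\to SH^*(U).
\]
On $H^*(C(\cL_0))=H^*(U)$ it counts planes in $U$ with a point constraint, which is the canonical map.

\subsection{The product and the BV operator}

\begin{proposition}\label{prop:product}
On cohomology, $\Phi(\sigma*\tau)=\Phi(\sigma)\cdot\Phi(\tau)$ and $\Phi(\Delta\sigma)=\Delta\Phi(\sigma)$.
\end{proposition}

\begin{proof}
Let $\sigma$ and $\tau$ be cycles on $\cL_k$ and $\cL_{k'}$. Take $m>k+1$ and $m'>k'+1$, and a cap datum close to $b(s)H^{m+m'}$. Allowing poles at $0$ and $a$ extends $\Phi$ to a chain map on the chains of $\cL_{k,k'}$ over $0\leq a\leq\frac12$. Inequality \eqref{eq:energy} holds with the sum of the two weights. Apply this chain map to \eqref{eq:fusion}. We find that $\Phi(\sigma*\tau)$ is cohomologous to the count of planes whose expansions at $0$ and $\frac12$ lie in $\sigma$ and $\tau$.

We now keep the poles at $0$ and $\frac12$ and vary the Floer data, with a parameter $\varrho\in(0,1]$. The constraints become
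\[
u(\varrho z)\in\sigma,\qquad u(\tfrac12+\varrho z)\in\tau .
\]
At $\varrho=1$ we use the datum above. For small $\varrho$ we use the datum obtained by gluing a pair of pants to caps for $H^m$ and $H^{m'}$, whose coordinates are $z/\varrho$ and $(z-\frac12)/\varrho$.

Up to a small perturbation, both Hamiltonian terms have the form $H_1\otimes\beta$. Here $d\beta\leq0$, $\beta$ vanishes near the poles, and $\beta=(m+m')dt$ at the output. These conditions are convex, so we can interpolate, keeping $J=J_0$ near the poles. Since $H_1\geq1$, Stokes' theorem shows that the action on the output end is at least $m+m'-k-k'$, up to a small error. On the necks it is positive by \eqref{eq:energy}. The proof of Proposition \ref{prop:chain} thus applies to this family. The end $\varrho\to0$ contributes $\Phi(\sigma)\cdot\Phi(\tau)$ by ordinary gluing. This proves the first identity.

For the second, $\Phi(\Delta\sigma)$ counts pairs $(\theta,u)$ with $u(e^{2\pi i\theta}z)\in\sigma$, for a fixed cap datum. Gluing a cap to the family of cylinders that defines $\Delta$ gives the same constraint, for a family of cap data depending on $\theta$. These data satisfy \eqref{eq:cap}, since $H^m$ is nearly autonomous. By convexity the family is homotopic to a constant one, and the homotopy gives the identity.
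\end{proof}

\section{Low-energy curves}\label{sec:low}

It remains to prove that $\Phi$ is an isomorphism. We do this one level at a time.

\begin{theorem}\label{thm:level}
Let $k\geq0$ and $0<c<1$. There are admissible Hamiltonians $H$, arbitrarily $C^0$--close to the constant $k+c$, for which $\Phi:C(\cL_k)\to CF^*(H)$ is a quasi-isomorphism.
\end{theorem}

On graded pieces, $\Phi$ is a version of the low-energy log PSS map, which is shown to be an isomorphism in \cite{GP}. Our Floer data are different, so we give a direct proof. It uses a rotating frame and a reduction to gradient lines, in the manner of \cite{SZ,CFHW}.

\subsection{Generators}

Fix a non-integer $m>2k+2$. Choose a smooth, convex, non-increasing function $g$ on $[0,\infty)$ with compact support. We require that $g'=-m$ near zero, that $g''>0$ wherever $-m<g'<0$, and that
\begin{equation}\label{eq:slow}
\rho\,g''(\rho)\leq\tfrac14 .
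\end{equation}
This is possible because $\int d\rho/\rho$ diverges. For small $\epsilon$ put
\[
G_\epsilon=\sum_i\epsilon\,g(\rho_i/\epsilon),\qquad H_\epsilon=k+c+G_\epsilon .
\]
Near $D$ we have $\lambda(X_{H_\epsilon})\geq m/2>k+1>H_\epsilon$.

The one-periodic orbits of $H_\epsilon$ in $U$ fill out the sets
\[
F_p=\{-g'(\rho_i/\epsilon)=p_i\text{ for all }i\},
\]
where $g'(\rho_i/\epsilon)$ is read as zero outside $N_i$. On $F_p$ the flow is the circle action $\psi_p^t$ generated by $-\sum p_i\rho_i$. By Stokes' theorem, the action of these orbits is
\begin{equation}\label{eq:orbit-action}
k+c-w(p)+O(\epsilon).
\end{equation}
It is positive exactly when $w(p)\leq k$.

The set $F_p$ is the minimum locus of $h_p=G_\epsilon+\sum p_i\rho_i$ on $N_I$, where $I=I(p)$. For a small $\eta>0$ independent of $\epsilon$, the sets $B_p=\{h_p\leq\min h_p+\eta\epsilon\}$ are disjoint and compact in $U$. The function $h_p$ has no critical points on $B_p\setminus F_p$.

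For $w(p)\leq k$, choose $f_p$ supported in the interior of $B_p$ so that $h_p+f_p$ is Morse--Smale on $B_p$ for the metric of $J_1$. We take $f_p$ so small that $f_p/\epsilon\to0$ in $C^\infty$ as $\epsilon\to0$. Our Hamiltonian is
\[
H(t,y)=H_\epsilon(y)+\sum_pf_p(\psi_p^{-t}y).
\]
Its flow preserves each $B_p$. Its orbits there are close to those of $H_\epsilon$, and have action \eqref{eq:orbit-action}. We say that they have weight $w(p)$. Their non-degeneracy will follow from Lemma \ref{lem:symmetric}.

The differential does not increase weight, and by \eqref{eq:energy} neither does $\Phi$. Call a cylinder or a cap \emph{low-energy} if it preserves weight. It suffices to show that the low-energy caps induce an isomorphism on the cohomology of the graded pieces.

\subsection{Symmetry of the solutions}

By \eqref{eq:energy}, a low-energy cap has energy less than one. A non-constant holomorphic sphere has area at least one. So these caps do not bubble even at the origin, and integrability is no longer needed there.

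For a general $J$ preserving the $TD_i$, define the jet of $u$ to be the jet of the real path $u|_\R$ at the origin. Taylor expansion in holomorphic coordinates identifies such jets with complex jets. The intersection multiplicity with $D_i$ is the order of contact of this path, and jet evaluation is still a submersion on the universal moduli space \cite[\S\S6--7]{CM}.

Let $\cM_p(x)$ be the space of all low-energy caps of contact order $p$ with output $x$. It is compact up to breaking, and it maps to the jet manifolds of $\Cont_p$. The graded map is given by intersecting cycles with these maps. By the usual cobordisms, we may compute it on cohomology with any data for which the low-energy moduli spaces are regular, and with any locally finite cycles transverse to them. We take $J=J_1$ everywhere, and
\[
H_s=b(s)H_\epsilon+b(s+1/\epsilon)(H-H_\epsilon).
\]
By \eqref{eq:action}, all low-energy solutions for these data have energy $O(\epsilon)$.

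\begin{lemma}\label{lem:fourier}
Let $\xi:\R\times S^1\to\C$ be smooth and bounded, with mean zero on every circle. If $|\partial_s\xi+i\partial_t\xi|\leq\pi|\xi|$, then $\xi=0$.
\end{lemma}

\begin{proof}
On functions of mean zero, $i\partial_t$ has no spectrum in $(-2\pi,2\pi)$. Apply variation of constants separately to the positive and the negative Fourier modes of $\xi$. Each part has norm at most $\frac1{2\pi}\cdot\pi\sup_s\|\xi\|$. Hence $\sup_s\|\xi\|\leq2^{-1/2}\sup_s\|\xi\|$.
\end{proof}

\begin{lemma}\label{lem:symmetric}
The following hold for small $\epsilon$.
\begin{enumerate}
\item A low-energy cylinder lies in a single $B_p$. A low-energy cap of contact order $p$ lies in $N_I$, and lies in $B_p$ for $s\leq-1/\epsilon$.
\item In both cases $v=\psi_p^{-t}u$ is independent of $t$.
\item Every bounded solution of the linearized equation along $v$ is independent of $t$. For caps we consider the solutions that extend over the origin and preserve the contact order.
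\end{enumerate}
The orbits in the sets $B_p$ are included, as cylinders independent of $s$.
\end{lemma}

\begin{proof}
We argue by contradiction along a sequence $\epsilon\to0$, passing to subsequences freely. Multiply $\omega$ and the Hamiltonians by $1/\epsilon$. The equation is unchanged and the energies become bounded.

Given base points in $Y$, let $I'$ be the set of $i$ for which $\rho_i/\epsilon$ stays bounded at these points. In rescaled equivariant Darboux coordinates, the data converge smoothly to standard $\C^n$ with the Hamiltonian $\sum_{i\in I'}g(\pi|y_i|^2)$, up to a constant. There is no non-constant holomorphic plane of finite energy in $\C^n$, so the rescaled solutions have bounded gradient.

In any limit the equation decouples. The components $u_j$ with $j\notin I'$ are holomorphic of finite energy, and hence constant. A component $u_i$ with $i\in I'$ is either identically zero or has only zeros of positive index. Where it is nonzero it satisfies
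\begin{equation}\label{eq:scalar}
(\partial_s+i\partial_t)\log u_i+2\pi b(s)\,g'(\pi|u_i|^2)=0,
\end{equation}
with $b=1$ for cylinders. By \eqref{eq:slow}, solutions of the linearization of \eqref{eq:scalar} satisfy the inequality in Lemma \ref{lem:fourier}.

(1) Suppose that the output lies in $B_q$. Its rescaled $C^0$--distance from the family of orbits through $F_q$ tends to zero. All other orbits of $H_\epsilon$ in $Y$ stay a definite distance from this family. Fix a smaller distance $d>0$, and let $s_\epsilon$ be the least $s$ at which $u(s,\cdot)$ is at distance $d$ from the family. We claim that $s_\epsilon$ does not exist for cylinders, and is bounded below for caps.

Otherwise the translates by $s_\epsilon$ converge to a finite energy cylinder in $\C^n$, whose loop at $s=0$ is not an orbit. For $i\in I'$, the component $u_i$ is bounded away from zero on $s\leq0$. It is a limit of nowhere vanishing functions, so it has no zeros, and all its loops have winding number $-q_i$. Whenever such a loop is close to zero, \eqref{eq:scalar} gives
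\[
\frac d{ds}\int\log|u_i|\,dt=2\pi(m-q_i)>0 .
\]
So $u_i$ cannot converge to the isolated orbit at zero as $s\to\infty$. At both ends it therefore approaches orbits of winding number $-q_i$, which for $q_i=0$ are constants, possibly escaping to infinity. All of these have the same action. Hence the limit has zero energy, a contradiction.

Since $d$ was arbitrary, this proves (1) for cylinders. It also shows that limits along cylinders, or far out on the end of a cap, are orbits through $F_q$. The caps themselves converge to a plane in $\C^n$ that approaches this family at infinity, and $I'$ contains $I(p)$ and $I(q)$. For $i\in I'$, the component $u_i$ of the plane is not identically zero. So it vanishes only at the origin, to order $p_i$. Comparing winding numbers gives $p=q$, and (1) follows.

(2) and (3). First consider a limit plane, and put $v_i=e^{2\pi ip_it}u_i$. The function $\partial_t\log v_i$ is bounded, has mean zero, and solves the linearization of \eqref{eq:scalar}. It vanishes by Lemma \ref{lem:fourier}. So every limit of the maps $v$ is independent of $t$.

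By (1), before taking the limit, $v$ satisfies
\begin{equation}\label{eq:rotating}
\partial_sv+J_1\partial_tv+\nabla\Bigl(b(s)G_\epsilon+\sum p_i\rho_i+b(s+1/\epsilon)f_p\Bigr)=0,
\end{equation}
where both cutoff functions are replaced by one for cylinders. This equation is invariant under translation in $t$. If (2) fails, let $\xi=\partial_tv$. If (2) holds and (3) fails, let $\xi$ be the $t$--derivative of the offending solution.

In either case $\xi$ is a nonzero bounded solution of the linearized equation, and has mean zero in our coordinates. For caps, it corresponds to a section of $u^*TY$ that is smooth at the origin and whose $i$th component vanishes there to order at least $p_i$. This is because the symmetry preserves contact orders.

Normalize so that $\sup|\xi|=1$, and take a limit at points where $|\xi|\geq\frac12$. We obtain a nonzero bounded solution of mean zero along a map $v$ independent of $t$. Lemma \ref{lem:fourier} applies to $\xi_j$ for $j\notin I'$. It also applies to $\xi_i/v_i$ for $i\in I'$, which is bounded by the condition on orders of vanishing. So the limit is zero, a contradiction.
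\end{proof}

\subsection{Reduction to Morse theory}

\begin{proof}[Proof of Theorem \ref{thm:level}]
By Lemma \ref{lem:symmetric}, the orbits in $B_p$ correspond to the critical points of $h_p+f_p$, and they are non-degenerate. So $H$ is admissible. The low-energy cylinders are the negative gradient lines of $h_p+f_p$.

By \eqref{eq:slow}, the Hessian at a critical point has norm at most $\pi+o(1)$, which is less than $2\pi$. So the degree of an orbit in the rotating frame is its Morse index \cite{SZ}. By Lemma \ref{lem:symmetric}(3) and the Morse--Smale condition, the kernel of the linearized operator of a cylinder has dimension equal to the index. Hence the cylinders are regular.

The low-energy caps are the $t$--independent solutions of \eqref{eq:rotating}. Conversely, start at any point of $B_p$ at time $s_0=-2-1/\epsilon$, and follow this ordinary differential equation forward. The path stays in $B_p$ until $s=-2$. For $i\in I$, the functions $\rho_i$ remain $O(\epsilon)$ until $s=-1$, and after that $\sum p_i\rho_i$ decays exponentially. The path never meets $D$, since the flow preserves $D$. So $\psi_p^tv$ extends over the origin by removal of singularities, and winding numbers show that its contact order is $p$.

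Taking jets gives a continuous map $e:B_p\to\Cont_p$. Evaluation at $s_0$ identifies $\cM_p(x)$ with the unstable manifold of $x$ in $B_p$, and the jet map with the restriction of $e$.

These caps are regular too. The rotating frame is the boundary value of the frame $z^{p_i}\partial/\partial y_i$, which generates the sections preserving the contact order. So the Fredholm index is the Morse index of $x$. By Lemma \ref{lem:symmetric}(3), the kernel has at most that dimension.

Orient the unstable manifolds by identifying them with the spaces $\cM_p(x)$. The sign of a rigid cylinder from $x'$ to $x$ is the sign with which $\cM_p(x')$ appears in the boundary of $\cM_p(x)$ along that cylinder. This is also the sign in the Morse complex. So the graded complex is the direct sum of the Morse cochain complexes of the $B_p$. The graded map intersects a cycle with the images of the unstable manifolds. It therefore induces the direct sum of the maps
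\[
e^*:H^*(\Cont_p)\to H^*(B_p).
\]

It remains to see that $e$ is a homotopy equivalence. Let $\tilde N$ be the real oriented blow-up of $N_I\setminus\bigcup_{j\notin I}D_j$ along the $D_i$, $i\in I$. Its deepest face is a torus bundle $\Sigma_I$ over $D_I^\circ$. The direction in which $u|_{\R_{>0}}$ approaches $D$ defines a homotopy equivalence $\Cont_p\to\Sigma_I$. The paths $v$ are exactly the restrictions $u|_{\R_{>0}}$. They give a homotopy from the inclusion $B_p\to\tilde N$ to the composite
\[
B_p\xrightarrow{\ e\ }\Cont_p\to\Sigma_I\to\tilde N .
\]
The functions $\sqrt{\rho_j}$ are independent collar coordinates, so they can be varied one at a time. This shows that the inclusions $\Sigma_I\subset\tilde N$ and $F_p\subset B_p\subset\tilde N$ are homotopy equivalences. Hence so is $e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For each $k$, choose $H_k$ as in Theorem \ref{thm:level}, with $k<H_k<k+1$. This sequence is increasing and cofinal. By Proposition \ref{prop:limit}, $\Phi$ is a direct limit of isomorphisms. Every admissible $H<k+1$ lies below one of the Hamiltonians of Theorem \ref{thm:level}, with $c$ close to one. So $F_kSH^*(U)$ is exactly the image of $H^*(C(\cL_k))$. The remaining assertions were proved in section \ref{sec:map}.
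\end{proof}

\begin{remark}
The maps in Theorem \ref{thm:level} are filtered quasi-isomorphisms, so they also identify the spectral sequences of the two filtrations. Budur's conjecture includes a clause matching these with the spectral sequence of \cite{GP}. Ours is defined by the same winding filtration and the same low-energy counts, but we have not written out a chain-level comparison with the Floer data of that paper.
\end{remark}

\section{Galois action and weights}\label{sec:weights}

\begin{proof}[Proof of Theorem \ref{thm:weights}]
By \eqref{eq:degree}, each chart $S\times\Af^\infty\to\cL$ carries a locally constant integer $d$ such that a $j$--chain on $S$ has degree $2d-j$. Let $\omega_S$ be the \'etale dualizing complex with coefficients $\Z/m$. The pullbacks of $\omega_S[-2d](-d)$ agree on overlaps, by the formula for the dualizing complex of a smooth morphism. They have no negative local self-extensions. So they glue uniquely \cite[3.2.4]{BBD} to a complex $\cK$ on $\cL$, as in \cite{Dr}.

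The restriction of $\cK$ to the open stratum $\Cont_p\subset\cL_{w(p)}$ is $\Z/m[-2\mu](-\mu)$. Artin's comparison theorem on the strata, the localization sequences and Remark \ref{rem:sheaf} give
\[
H^*_{\text{\'et}}(\cL_k,\cK)\cong H^*(C(\cL_k)\otimes\Z/m).
\]

The operations also have \'etale descriptions. The positive real ray in $\Gm$ is Poincar\'e dual to the Kummer class of $a$ in $H^1(\Gm,\Z/m(1))$. So fusion is the external product with this class on $\Gm\times\cL_k\times\cL_{k'}$, followed by the connecting map for $\cL_{k+k'}\subset\cL_{k,k'}$. The two Tate twists cancel. Up to sign, $\Delta$ is the K\"unneth component along $H^1(\Gm)=\Z/m(-1)$ of pullback by the rotation action $\Gm\times\cL_k\to\cL_k$.

(1) Conjugation gives isomorphisms of schemes between the loop spaces and collision families of $U$ and of $U'$. Use them to transport the integers $d$. We obtain an isomorphism of algebras that multiplies $\Delta$ by a unit, namely the value of the cyclotomic character. Rescaling degree $j$ by the $j$th power of a suitable unit removes this factor. Now apply Theorem \ref{thm:main}.

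(2) Choose $F$ so that the embedding of $Y$ and all components of all strata of $D$ are defined over $F$. The integers $d$ are determined by the values of $\mu$ on the components of the $\Cont_p$, so they are Galois invariant. Hence the Galois group acts, compatibly with the operations. The groups $H^*(C(\cL_k))$ are finitely generated. We may thus pass to $\Q_\ell$--coefficients, and then to the limit over $k$.

(3) The representation $H^j(\cL_k,\cK)$ is a finite extension of subquotients of the groups $H^{j-2\mu}(Q)(-\mu)$, where $Q$ is a component of some $Q_I$. There are only finitely many varieties $Q_I$. Choose a geometric Frobenius element at a closed point of good reduction for all of them. By Deligne's theorem \cite{De}, the weights of $H^c(Q)$ lie between $c$ and $\min(2c,2n)\leq c+n$.

So this element acts locally finitely on $SH^j(U;\bar\Q_\ell)$, with weights between $j$ and $j+n$. Let $SH^{j,\nu}$ be the sum of the generalized eigenspaces of weight $j+\nu$. The product adds weights and $\Delta$ lowers them by two. The same element splits the weight filtration of $H^*(U)$. Finally, choose an isomorphism $\bar\Q_\ell\cong\C$.
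\end{proof}

\section{Log Calabi--Yau varieties}\label{sec:lcy}

We now prove Theorem \ref{thm:lcy}.

\subsection{The theta basis}

If $\Omega$ has at most simple poles, then $\mu\geq0$. Equality holds exactly when $p$ is supported on the polar components of $D$. The connected components of these $\Cont_p$ are the integral points of the cone over the dual complex of the polar divisor, that is, the elements of $U^{\mathrm{trop}}(\Z)$. Let $\theta_p$ be the fundamental chain of such a component.

There are no chains of negative degree. Each $\theta_p$ is a cycle, since in a chart its frontier has real codimension at least two. The part of highest weight of any degree zero cycle is a combination of the $\theta_p$. By induction on weight, the $\theta_p$ form a basis of $LH^0(U)$.

In a chart of $\cL_{k,k'}$, the closure of $\Gm\times\theta_p\times\theta_q$ is a variety flat over $\Af^1$. By \eqref{eq:fusion}, $\theta_p*\theta_q$ is the cycle of its fiber at $a=0$. This cycle is effective. Together with Theorem \ref{thm:main}, this proves part (1). For surfaces we recover \cite[Theorem 1.2]{Pa}, together with a formula for the product.

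\subsection{Top weight cohomology}

Assume now the hypotheses of parts (2) and (3). We use three results of Budur \cite[Theorems 1.2, 1.5 and 1.8]{Bu}.
\begin{enumerate}
\item[(a)] The spectral sequence of the pole filtration is one of BV algebras. On its first page, the product of classes on $\Cont_p$ and $\Cont_q$ is the cup product of their restrictions to $\Sigma_{I(p+q)}$.
\item[(b)] The associated graded ring of $LH^0(U)$ is the Stanley--Reisner ring of $D$. In particular $LH^0(U;\C)$ is reduced.
\item[(c)] If $\Spec LH^0(U;\C)$ is smooth, then $LH^*(U;\C)$ is its algebra of polyvector fields, and $\Delta$ is the divergence for an algebraic volume form.
\end{enumerate}

Suppose that $D_1,\dots,D_n$ meet at a point, and let $e_i$ be the corresponding unit contact orders. Rotation acts on $\Cont_p\simeq\Sigma_I$ through the circle with weights $-p$. By (a), on the first page the bracket with $\theta_{e_i}$ is, up to sign, restriction followed by contraction with the $i$th circle. So the leading coefficient of
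\[
\{\cdots\{[\Omega],\theta_{e_1}\},\dots,\theta_{e_n}\}\in SH^0(U;\C)
\]
at that point is, up to sign, the integral of $\Omega$ over the linking torus. This residue is nonzero, and hence so is the bracket.

An isomorphism of Liouville completions transports the grading, the BV algebra and the map from ordinary cohomology to $U'$. Apply Theorem \ref{thm:weights}(3) to $U'$. Elements with $\nu>0$ are nilpotent, so by (b) all of $SH^0$ has $\nu=0$. Each bracket lowers $\nu$ by one. The class in $H^n(U')$ corresponding to $[\Omega]$ must therefore have a nonzero component with $\nu=n$, that is, of weight $2n$. This proves part (2).

\subsection{The cohomology of the mirror}

The first assertion of part (3) follows from (c) and Theorem \ref{thm:main}. As above, $SH^0(U)$ has weight zero. A polyvector field of degree $j$ is determined by its $j$--fold brackets with functions. Hence $SH^j(U)$ is pure of weight $2j$.

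Consider the equivariant cohomology $\varinjlim_kH^*_{\Gm}(\cL_k,\cK)$ for loop rotation, with $\Q_\ell$--coefficients. It is a module over $\Q_\ell[u]$, where $u$ has degree two and weight two. It is the abutment of a first quadrant spectral sequence with second page $SH^*(U)[u]$ and $d_2=\pm u\Delta$.

The differential $d_{2r}$ maps a subquotient of $SH^j$, of weight $2j$, to a subquotient of $u^rSH^{j+1-2r}$, of weight $2j+2-2r$. So it vanishes for $r>1$. On the other hand, for $p\neq0$ the group $\Gm$ acts on $Q_{I(p)}$ with finite stabilizers. These strata therefore contribute only $u$--torsion. Inverting $u$, we obtain an isomorphism of spaces graded by degree and weight,
\[
H^*\bigl(SH^*(U),\Delta\bigr)[u^{\pm1}]\cong\Gr^WH^*(U)[u^{\pm1}].
\]
Multiplication by $u$ preserves the difference $\nu$ between weight and degree. On the left, the part with a given $\nu$ is generated by $H^\nu(SH^*(U),\Delta)$. Contraction with the volume form identifies this group with the de Rham cohomology $H^{n-\nu}(U^\vee)$. On the right, the same part is generated by $\bigoplus_j\Gr^W_{j+\nu}H^j(U)$. Comparing ranks gives \eqref{eq:pw}, and completes the proof of Theorem \ref{thm:lcy}.

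\end{document}
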